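# Global well-posedness and scattering for the defocusing energy-critical and modified Zakharov–Kuznetsov equations in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the defocusing energy-critical (quintic) Zakharov–Kuznetsov equation on $\mathbb R^3$ is globally well-posed in $\dot H^1$ and that every solution scatters. We also prove scattering in $H^1$ for the defocusing modified (cubic) equation. No smallness or symmetry is assumed. The main new tool is a transverse Morawetz inequality whose convex weight is fitted, by optimal transport, to the trajectory of the solution.

## 1. Introduction

Write $z=(x,y)\in\mathbb R\times\mathbb R^2$, with dual variable $\zeta=(\xi,\eta)$. We study real solutions of
$$
\partial_tu+\partial_x\Delta u=\partial_x(u^p),\qquad u(0)=u_0,\qquad p\in\{3,5\}. \tag{1.1}
$$
The mass and the energy are
$$
M(u)=\int u^2,\qquad E(u)=\int e,\qquad e=\tfrac12|\nabla u|^2+\tfrac1{p+1}u^{p+1}.
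$$
For $p=5$ the scaling $u\mapsto N^{1/2}u(N^3t,Nz)$ preserves both the equation and the energy. Put
$$
\mathcal H=\dot H^1(\mathbb R^3)\ \text{ if }p=5,\qquad \mathcal H=H^1(\mathbb R^3)\ \text{ if }p=3,\qquad U(t)=e^{-t\partial_x\Delta}.
$$
A *solution* on an interval $I$ is a function $u\in C(I;\mathcal H)$ that satisfies Duhamel's formula and whose Strichartz norm $X$, defined in §2.2, is finite on compact subintervals.

**Theorem 1.1.** *Let $p\in\{3,5\}$ and $u_0\in\mathcal H$.*

1. *Equation (1.1) has a unique global solution, and*
$$\|u\|_{X(\mathbb R)}+\|u\|_{L^{12}(\mathbb R\times\mathbb R^3)}\le C(\|u_0\|_{\mathcal H}).$$
2. *There are $u_\pm\in\mathcal H$ with $\|u(t)-U(t)u_\pm\|_{\mathcal H}\to0$ as $t\to\pm\infty$. The maps $u_0\mapsto u_\pm$ are bijections of $\mathcal H$.*
3. *The map $u_0\mapsto u$ is smooth from $\mathcal H$ to $C_b(\mathbb R;\mathcal H)$. If $u_0\in H^k$ for an integer $k\ge1$, then $\sup_t\|u(t)\|_{H^k}<\infty$.*

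For $p=5$ this is the Zakharov–Kuznetsov (ZK) counterpart of the theorem of Colliander, Keel, Staffilani, Takaoka and Tao [CKSTT] on the quintic Schrödinger equation.

### Previous results

For $p=5$, Linares and Ramos [LR] prove local well-posedness in $H^s$, $s>1$, as part of a theorem covering all dimensions $d\ge3$. Grünrock [G2] proves local well-posedness in $\dot H^1$, and global well-posedness for small data. Since the lifespan in a critical space depends on the profile of the data, energy conservation does not give global existence for large data.

For $p=3$, Grünrock [G1] proves local well-posedness for $s>1/2$, which gives global $H^1$ solutions. Kinoshita [Ki] treats small data at the critical regularity $s=1/2$.

Scattering for ZK equations has been proved for small data [FLP, HK, CoK] and for the final state problem [Seg]. Large-data scattering is known for one-dimensional relatives. It is due to Dodson [D] and Farah–Linares–Pastor–Visciglia [FLPV] for generalized KdV, and to Campos–Linares–Santos [CLS] for fractional dispersion. These proofs rest on Tao's monotonicity formula [T], which says that the centre of energy outruns the centre of mass. That statement fails even for free ZK waves, because the speed $3\xi^2+|\eta|^2$ is not an increasing function of $|\zeta|^2$.

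To my knowledge, Theorem 1.1 is the first large-data global regularity theorem for an energy-critical ZK equation, and the first theorem giving scattering for arbitrary initial data for a ZK equation in dimension $d\ge2$.

### Method

In §3 we follow Kenig and Merle [KM] and reduce the theorem to excluding a solution that is compact modulo symmetries. In §4 we show, for $p=5$, that this solution drifts in the $x$ direction faster than low-frequency waves can travel. Together with decay and double Duhamel arguments in the spirit of [CKSTT, KV], this gives finite mass and a fixed length scale.

It remains to exclude a soliton-like solution whose transverse centre $y(t)$ may wander. There is no Galilean symmetry, and the transverse momentum $\int u\,\partial_x^{-1}\nabla_yu$ is not defined on $H^1$. However, the path $y([0,T])$ has a neighbourhood of area $O(T)$. In §5 we construct a convex weight with bounded Hessian, with Laplacian at least $1$ on that neighbourhood, and with gradient only $O(\sqrt T)$. In §6 we use this weight in a Morawetz identity with $\partial_x^{-1}$ truncated at $|\xi|\sim\delta$, and obtain
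$$
T\lesssim \sqrt T\,\big(o(\delta^{-1})+T\delta\big)+o(T).
$$
This is false when $\delta$ is a small multiple of $T^{-1/2}$ and $T$ is large.

Testing a stress tensor against a Brenier map is an idea from Serre's compensated integrability [Ser]. Small Lipschitz functions with large derivatives on small planar sets appear in the work of Alberti, Csörnyei and Preiss [ACP].

### Notation

The letters $\mu,\nu$ denote numbers in $2^{\mathbb Z}$. We write $f_\mu=P_\mu f$, $f_{\le\mu}$ and $f_{>\mu}$ for smooth Littlewood–Paley projections on $\mathbb R^3$. Fix an even $\chi\in C_c^\infty((-2,2))$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$, and set $Q_\delta=\chi(D_x/\delta)$. On a time interval $I$, write
$$
\|h\|_{q,r}=\|h\|_{L^q_x(\mathbb R;\,L^r_{t,y}(I\times\mathbb R^2))}.
$$
We often use the elementary bound behind Hedberg's inequality:
$$
\sum_\mu\min(\mu^aA,\mu^{-b}B)\lesssim_{a,b} A^{b/(a+b)}B^{a/(a+b)},\qquad a,b>0. \tag{1.2}
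$$

## 2. Linear estimates and local theory

### 2.1. Kernels

**Lemma 2.1.** *Let $m\in C_c^\infty(\mathbb R^3\setminus\{0\})$, and let $K_\mu(t,\cdot)$ be the convolution kernel of $\partial_xU(t)m(D/\mu)$. With constants depending on $m$:*

- (a) $|K_\mu(t,z)|\lesssim\mu^4(1+\mu^3|t|+\mu|x|)^{-4/3}$.
- (b) $|K_\mu(t,z)|\lesssim\mu^4(1+\mu|x|)^{-10}$ *if* $|x|\ge C_1\mu^2|t|$.
- (c) $\int_{\mathbb R}\|Q_\delta K_\mu(t)\|_\infty\,dt\lesssim\delta$ *for all* $\mu$ *and* $\delta>0$.
- (d) *The kernel of $U(t)m(D)$ is* $O((1+|t|+|x|)^{-1})$.

*Proof.* By scaling take $\mu=1$. The kernels are bounded. The phase is $x\xi+y\cdot\eta+t\xi|\zeta|^2$, and its $\xi$ derivative has size $|x|$ when $|x|\ge C_1|t|$. Integration by parts gives (b), and the same bound for the kernel in (d). So only time decay remains to be proved in (a) and (d).

As in [LS], integration in $\eta$ shows that the kernel of $\partial_xU(t)Q_R$ is
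$$
\frac ct\int e^{i(x\xi+t\xi^3-|y|^2/(4t\xi))}\chi(\xi/R)\,d\xi .
$$
The third derivative of this phase is $6t+3|y|^2/(2t\xi^4)$, which has modulus at least $6|t|$. Van der Corput's lemma on each half-line gives the bound $C|t|^{-4/3}$. Taking $R$ large and convolving with $\check m\in L^1$ proves (a).

Next let $\sigma\le\sigma_0$ be small and $j\in\{0,1\}$. In the kernel of $\partial_x^j(Q_\sigma-Q_{\sigma/2})U(t)m(D)$, substitute $\xi=\sigma\xi'$. The amplitude becomes $\sigma^{1+j}$ times a uniformly smooth function supported in $|\xi'|\sim|\eta|\sim1$. The phase is a linear function plus $\sigma t(\xi'|\eta|^2+\sigma^2\xi'^3)$. The Hessian determinant of the last bracket is $8\xi'(3\sigma^2\xi'^2-|\eta|^2)$, which is bounded away from zero. By stationary phase, this kernel is
$$
O\big(\sigma^{1+j}(1+\sigma|t|)^{-3/2}\big).
$$
For $j=1$ the time integral of this bound is $O(\sigma)$. Summing over $\sigma=\delta,\delta/2,\dots$ gives (c) for $\delta\le\sigma_0$. For larger $\delta$, (c) follows from (a).

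For $j=0$ the sum over $\sigma=\sigma_0,\sigma_0/2,\dots$ is $O(|t|^{-1})$. The remaining operator $(1-Q_{\sigma_0})U(t)m(D)$ is covered by (a), with a different $m$. This proves (d). ∎

### 2.2. Strichartz norms

We use the Kato smoothing and $L^4$ estimates
$$
\||\nabla|Uf\|_{\infty,2}+\|Uf\|_{4,4}\lesssim\|f\|_2 \tag{2.1}
$$
from [LR, Propositions 3.3 and 1.3]. The second is stated there on a unit time interval and holds globally by scaling.

Put $s(q,r)=\frac32-\frac1q-\frac5r$. We claim that
$$
\|Uf_\mu\|_{q,r}\lesssim\mu^{s(q,r)}\|f_\mu\|_2\quad\text{if }\tfrac1q+\tfrac1r<\tfrac12, \tag{2.2}
$$
$$
\|\partial_xUf_\mu\|_{r,r}\lesssim\mu^{1+s(r,r)}\|f_\mu\|_2\quad\text{if }r>\tfrac72. \tag{2.3}
$$
By scaling take $\mu=1$. Lemma 2.1(d), $TT^*$ and Young's inequality in $x$ give (2.2) for $r=\infty$ and $q>2$. Hölder's inequality between this case and Kato smoothing gives the rest of (2.2). By Lemma 2.1(a) and interpolation,
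$$\|\partial_x^2U(t)m(D)\|_{L^{r'}\to L^r}\lesssim(1+|t|)^{-\frac43(1-\frac2r)}.$$
The right side is in $L^{r/2}_t$ when $r>7/2$, so $TT^*$ gives (2.3).

Define
$$
\begin{aligned}
p=5:&\quad \|u\|_X=\|u\|_{\frac92,18}+\|u_x\|_{9,\frac{18}5}, && \|G\|_{\mathcal N}=\|G\|_{1,2};\\
p=3:&\quad \|u\|_X=\|u\|_{\frac{36}{13},9}+\|u\|_{\frac{72}{17},\frac{72}{17}}+\|u_x\|_{\frac{18}5,\frac{18}5}, && \|G\|_{\mathcal N}^2=\|G\|_{1,2}^2+\|G\|_{\frac43,\frac43}^2 .
\end{aligned}
$$
In both cases Hölder's inequality gives
$$
\|u_1\cdots u_{p-1}\,\partial_xu_p\|_{\mathcal N}\lesssim\prod_{j=1}^p\|u_j\|_X. \tag{2.4}
$$
A *symmetry* is a map $gf=N^{1/2}f(N(\cdot-z_0))$, where $N>0$ is arbitrary if $p=5$ and $N=1$ if $p=3$.

**Lemma 2.2.** *We have $\|Uf\|_{X(\mathbb R)}+\|Uf\|_{12,12}\lesssim\|f\|_{\mathcal H}$. If $f_n$ is bounded in $\mathcal H$ and $\inf_n\|Uf_n\|_{X(\mathbb R)}>0$, then along a subsequence there are symmetries $g_n$ and times $t_n$ such that $U(t_n)g_nf_n\rightharpoonup\phi\ne0$ in $\mathcal H$.*

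*Proof.* All exponents in $X$ lie in the open ranges (2.2) and (2.3). For small $\vartheta>0$ we may therefore combine those estimates with
$$
\|h\|_{q,r}\le\|h\|_{(1-\vartheta)q,(1-\vartheta)r}^{1-\vartheta}\|h\|_{L^\infty}^\vartheta. \tag{2.5}
$$

Let $p=5$. Put $a_\mu=\mu\|f_\mu\|_2$ and $b(f)=\sup_\mu\mu^{-1/2}\|Uf_\mu\|_{L^\infty_{t,z}}\lesssim\|\nabla f\|_2$. Take either $h_\mu=Uf_\mu$ with $(q,r)=(\frac92,18)$ or $(12,12)$, where $s(q,r)=1$, or $h_\mu=\partial_xUf_\mu$ with $(q,r)=(9,\frac{18}5)$, where $s(q,r)=0$. For $1/q_\pm=1/q\mp\epsilon$ and small $\epsilon,\vartheta$, estimates (2.2) and (2.5) give
$$
\|h_\mu\|_{q_\pm,r}\lesssim\mu^{\pm\epsilon}a_\mu^{1-\vartheta}b(f)^\vartheta .
$$
Let $H_\pm=\sup_\mu\mu^{\mp\epsilon}|h_\mu|$. Since $q_\pm,r\ge3$ and $3(1-\vartheta)\ge2$,
$$
\|H_\pm\|_{q_\pm,r}^3\le\sum_\mu\|\mu^{\mp\epsilon}h_\mu\|_{q_\pm,r}^3\lesssim\|\nabla f\|_2^{3(1-\vartheta)}b(f)^{3\vartheta}.
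$$
By (1.2), $\sum|h_\mu|\lesssim(H_+H_-)^{1/2}$. Hence
$$
\|Uf\|_X+\|Uf\|_{12,12}\lesssim\|\nabla f\|_2^{1-\vartheta}b(f)^\vartheta.
$$
For the sequence $f_n$ this gives $b(f_n)\gtrsim1$. So we can choose $g_n,t_n$ with $|P_1U(t_n)g_nf_n(0)|\gtrsim1$, and then any weak limit is nonzero.

Let $p=3$. The $L^{12}$ bound was just proved. By (2.2) and (2.3), the three norms in $X$ cost $\mu^{7/12}$, $\mu^{1/12}$ and $\mu^{5/6}$. Thus $\|Uf_\mu\|_X\lesssim\min(\mu,\mu^{-1})^{1/12}\|f\|_{H^1}$, which is summable. Along a subsequence, $\|UP_\mu f_n\|_X\gtrsim1$ for one fixed $\mu$. Then (2.5) gives $\|UP_\mu f_n\|_{L^\infty}\gtrsim1$, and we conclude using translations only. ∎

**Lemma 2.3.** *Let $u(t)=U(t)f+\int_{t_0}^tU(t-s)G(s)\,ds$ on $I$, where $t_0$ is a point or an endpoint of $I$, possibly infinite. Then*
$$
\|u\|_{L^\infty\mathcal H}+\|u\|_X+\|u\|_{12,12}+\sup_\mu\mu^{1/4}\|\nabla u_\mu\|_{12,3}\lesssim\|f\|_{\mathcal H}+\|G\|_{\mathcal N}.
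$$
*Moreover $U(-t)u(t)$ is continuous in $\mathcal H$ and has limits at the endpoints of $I$.*

*Proof.* The free term is covered by Lemma 2.2 and (2.2), since $s(12,3)=-\frac14$. The dual of (2.1) gives $\|\int_JU(-s)G\,ds\|_{\mathcal H}\lesssim\|G\|_{\mathcal N(J)}$ for every interval $J$. This proves the assertions in $\mathcal H$.

For the other norms we use the Christ–Kiselev argument [ChK]. For disjoint time intervals $I_j$ and $\ell=\min(q,r)$, Minkowski's inequality gives
$$
\sum_j\|1_{I_j}G\|_{\mathcal N}^2\le\|G\|_{\mathcal N}^2,\qquad \Big\|\sum_j1_{I_j}h_j\Big\|_{q,r}^\ell\le\sum_j\|h_j\|_{q,r}^\ell .
$$
We may assume $t_0=\inf I$ and $\|G\|_{\mathcal N}=1$. Let $I_{k,j}$, $0\le j<2^k$, be the preimages of the dyadic intervals of length $2^{-k}$ under $t\mapsto\|1_{s<t}G\|_{\mathcal N}^2$. Then $\|1_{I_{k,j}}G\|_{\mathcal N}\le2^{-k/2}$, and the Duhamel term equals
$$
\sum_{k\ge1}\sum_{j\text{ even}}1_{I_{k,j+1}}(t)\,U(t)\int_{I_{k,j}}U(-s)G\,ds .
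$$
The $k$-th term has norm $O(2^{k/\ell-k/2})$. This is summable, because $\ell>2$ for each of our norms. ∎

### 2.3. Local theory

The exponents in $X$ are at most $18$. So $\|u\|_{X(I)}$ is continuous in the endpoints of $I$, and $\sum_j\|u\|_{X(I_j)}^{18}\lesssim\|u\|_{X(I)}^{18}$ for disjoint $I_j\subset I$. An interval on which $\|u\|_X\le A$ can therefore be cut into $C(A,\epsilon)$ intervals on which $\|u\|_X\le\epsilon$. The contraction principle, (2.4) and Lemma 2.3 now give the following standard facts.

**(L1)** There is $\epsilon_0>0$ such that, if $\|Uf\|_{X(I)}<\epsilon_0$, the equation
$$u=Uf+\int_{t_0}^tU(t-s)\partial_x(u^p)\,ds$$
has a unique solution in $X(I)$. Here $t_0=\pm\infty$ is allowed. The solution satisfies $\|u\|_X\le2\|Uf\|_X$ and depends smoothly on $f\in\mathcal H$ as an element of $X\cap C_b\mathcal H$. Every datum has a unique maximal solution. If its $X$ norm is finite up to an end of its lifespan, then that end is infinite and the solution scatters there.

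**(L2)** Let $v_n\in C(I;\mathcal H)$ be bounded in $X(I)$ and solve the equation in (1.1) up to a forcing term that tends to $0$ in $\mathcal N(I)$. If $s_n\in I$ and $\|f_n-v_n(s_n)\|_{\mathcal H}\to0$, then for large $n$ the solution with $u_n(s_n)=f_n$ exists on $I$, and $u_n-v_n\to0$ in $X\cap L^\infty\mathcal H$.

The solution map in (L1) is smooth and commutes with translations. So for Schwartz data all spatial derivatives of $u$ lie in $C(I;\mathcal H)$. For such solutions put $w=-\Delta u+u^p$. Then $u_t=w_x$ and $e_t=\nabla\cdot(w_x\nabla u)+\frac12\partial_x(w^2)$. Integration by parts gives
$$
\frac d{dt}\int\varphi u^2=\int u^2\Delta\varphi_x-\varphi_x\Big(|\nabla u|^2+\frac{2p}{p+1}u^{p+1}\Big)-2u_x\nabla\varphi\cdot\nabla u
$$
for $\varphi\in C_c^\infty(\mathbb R^3)$, and
$$
\frac d{dt}\int\varphi e=-\int\varphi'\big(\tfrac12w^2+|\nabla u_x|^2+pu^{p-1}u_x^2\big)+\tfrac12\int\varphi'''u_x^2
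$$
for $\varphi=\varphi(x)\in C_b^\infty(\mathbb R)$.

Approximate a general solution by these on short intervals. It follows that $E$ is conserved and that
$$
\Big|\int\chi(|z|/R)\,\big(u(t)^2-u(s)^2\big)\Big|\lesssim E\,|t-s|/R. \tag{2.6}
$$
Here we used $\int_{|z|<2R}u^2\lesssim R^2\|u\|_6^2$. In particular $M\in[0,\infty]$ is conserved. If $\varphi'\ge0$ and $s<t$, Fatou's lemma also gives
$$
\int\varphi\,e(t)-\int\varphi\,e(s)\le\int_s^t\!\!\int\big(-p\varphi'u^{p-1}u_x^2+\tfrac12\varphi'''u_x^2\big). \tag{2.7}
$$

We need one more nonlinear estimate. Put $\mathcal Gf=\sup_\mu\mu|f_\mu|$, so that $\|\mathcal Gf\|_2\lesssim\|\nabla f\|_2$.

**Lemma 2.4.** *For $f\in\dot H^1$,*
$$
\|P_\nu(f^5)\|_1\lesssim\|\nabla f\|_2^4\Big(\nu^{-1}\sum_{\mu\le\nu}\|f_\mu\|_\infty+\sup_{\mu>\nu}\mu^{-1}\|f_\mu\|_\infty\Big).
$$
*For both values of $p$, $\|P_\nu(f^p)\|_1\lesssim_\nu\|f\|_{\mathcal H}^p$.*

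*Proof.* Let $l=f_{\le\nu}$ and $h=f_{>\nu}$. Then $|f^5-l^5|\lesssim|h|l^4+|h|^5$. We have
$$
\|P_\nu(l^5)\|_1+\|hl^4\|_1\lesssim\nu^{-1}\|\nabla f\|_2\|l\|_8^4\le\nu^{-1}\|\nabla f\|_2\|l\|_6^3\|l\|_\infty .
$$
Put $\alpha=\sup_{\mu>\nu}\mu^{-1}\|f_\mu\|_\infty$. By (1.2), $h^2\lesssim\alpha\,\mathcal Gf$, so $\int|h|^5\lesssim\alpha\|\mathcal Gf\|_2\|h\|_6^3$. This proves the first claim. The second follows from Bernstein's inequality if $p=5$, and from $H^1\subset L^3$ if $p=3$. ∎

## 3. A minimal counterexample

The quantity $\mathcal E(f)=\frac12\|f\|_{\mathcal H}^2+\frac1{p+1}\int f^{p+1}$ is conserved. Let $\Lambda(a)$ be the supremum of the $X$ norms of maximal solutions with $\mathcal E\le a$, and let $\mathcal E_c=\sup\{a:\Lambda(a)<\infty\}$. By (L1), $\mathcal E_c>0$.

**Until the last paragraph of §6, assume for contradiction that $\mathcal E_c<\infty$.**

Let $S_\pm(f)$ be the $X$ norms of the solution with datum $f$ on its forward and backward maximal intervals.

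**Lemma 3.1.** *Suppose $\limsup\mathcal E(f_n)\le\mathcal E_c$ and $S_\pm(f_n)\to\infty$ for both signs. Then, after applying symmetries, a subsequence converges in $\mathcal H$ to some $\phi$ with $S_\pm(\phi)=\infty$.*

*Proof.* By (L1) and Lemma 2.2, we may assume $U(t_n)f_n\rightharpoonup\phi\ne0$. We may also assume that $t_n\equiv0$ or $t_n\to\pm\infty$. Put $r_n=f_n-U(-t_n)\phi$. Then
$$
\mathcal E(f_n)=\mathcal E(U(-t_n)\phi)+\mathcal E(r_n)+o(1). \tag{3.1}
$$
For the quadratic part this follows from weak convergence. For the potential part it is the Brezis–Lieb lemma if $t_n\equiv0$. Otherwise $\|U(-t_n)\phi\|_{p+1}\to0$, by Lemma 2.1(d) and density.

By (L1) there is a maximal solution $v$ with $\|v(-t_n)-U(-t_n)\phi\|_{\mathcal H}\to0$. It satisfies $\mathcal E(v)=\lim\mathcal E(U(-t_n)\phi)>0$.

Suppose that $\|r_n\|_{\mathcal H}\gtrsim1$ along a subsequence. Let $w_n$ be the solution with $w_n(-t_n)=r_n$. By (3.1), $\mathcal E(v)<\mathcal E_c$ and $\limsup\mathcal E(w_n)<\mathcal E_c$. Hence $v$ and $w_n$ are global and uniformly bounded in $X(\mathbb R)$ for large $n$.

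*Claim: along a subsequence, $w_n\to0$ and $\nabla w_n\to0$ in $L^3_{\rm loc}(\mathbb R^4)$.*

The equation and the energy bound give weak equicontinuity in time. So we may assume $w_n(t)\rightharpoonup w(t)$ in $\mathcal H$ for every $t$. Then $P_{\le\mu}w_n$ and its gradient converge pointwise and boundedly. By Bernstein's inequality and Lemma 2.3,
$$\|P_{>\mu}w_n\|_{L^\infty_t L^3_z}\lesssim\mu^{-1/2},\qquad\|\nabla P_{>\mu}w_n\|_{12,3}\lesssim\mu^{-1/4}.$$
Thus $w_n\to w$ and $\nabla w_n\to\nabla w$ in $L^3_{\rm loc}$, and $w\in X(\mathbb R)$ by Fatou's lemma.

For $\hat\psi\in C_c^\infty(\mathbb R^3\setminus\{0\})$, we have
$$
\langle w_n(t),\psi\rangle=\langle U(t)U(t_n)r_n,\psi\rangle-\int_{-t_n}^t\langle w_n(s)^p,\partial_xU(s-t)\psi\rangle\,ds .
$$
The first term on the right tends to $0$. The integrand converges for each $s$, by Rellich's theorem. By Lemmas 2.1(a) and 2.4 it is $O((1+|t-s|)^{-4/3})$, uniformly in $n$. Therefore $w$ solves the equation in (L1) with $f=0$ and $t_0=-\lim t_n$. By uniqueness $w=0$, which proves the claim.

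Expand $\partial_x[(v+w_n)^p-v^p-w_n^p]$. Each term is a product as in (2.4) containing a factor $a\in\{v,v_x\}$ and a factor $b_n\in\{w_n,\partial_xw_n\}$. For a ball $B\subset\mathbb R^4$ and $\epsilon>0$,
$$
|ab_n|\le\epsilon|a|1_B+|a|\,1_{B^c\cup\{|b_n|>\epsilon\}}\,|b_n| .
$$
By the claim, $|B\cap\{|b_n|>\epsilon\}|\to0$. Apply Hölder's inequality as in (2.4), and let $n\to\infty$, then $\epsilon\to0$, then $B\uparrow\mathbb R^4$. All exponents are finite, so each term tends to $0$ in $\mathcal N(\mathbb R)$.

Since $(v+w_n)(-t_n)-f_n\to0$ in $\mathcal H$, (L2) now bounds $S_\pm(f_n)$. This is a contradiction, so $r_n\to0$.

If $t_n\to\pm\infty$, then $\|Uf_n\|_X\to0$ on one of the two half-lines. By (L1) this contradicts $S_\pm(f_n)\to\infty$. So $t_n\equiv0$ and $f_n\to\phi$. Finally, (L2) gives $S_\pm(\phi)=\infty$. ∎

Let
$$
\mathcal K=\{f\in\mathcal H:\ \mathcal E(f)\le\mathcal E_c,\ S_+(f)=S_-(f)=\infty\}.
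$$
This set is invariant under the flow and the symmetries, is closed by (L2), and does not contain $0$. It is nonempty. Indeed, there are solutions with $\mathcal E\le\mathcal E_c+1/n$ and $X$ norm at least $2n$ on some compact interval. Place the time origin so that the norm is at least $n$ on each side, and apply Lemma 3.1.

For $f\neq0$ define a scale $N(f)$ and a centre $z(f)$ as follows. Put $N(f)=1$ if $p=3$. If $p=5$, let $N(f)$ be the unique $N$ with $\|N(N^2-\Delta)^{-1/2}\nabla f\|_2^2=\frac12\|\nabla f\|_2^2$. Define $z(f)$ by
$$
\int\tanh\big(N(f)(z_j-z_j(f))\big)|\nabla f|^2\,dz=0,\qquad j=1,2,3.
$$
By strict monotonicity of the defining equations, these parameters are continuous in $f$. They transform naturally under symmetries. Lemma 3.1 therefore shows that
$$
\mathcal K_0=\{f\in\mathcal K:\ N(f)=1,\ z(f)=0\}
$$
is compact in $\mathcal H$. For a solution $u$ in $\mathcal K$, write $N(t)$ and $z(t)=(x(t),y(t))$ for the parameters of $u(t)$. Thus $u(t)=N(t)^{1/2}f(N(t)(\cdot-z(t)))$ for some $f\in\mathcal K_0$ depending on $t$.

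**Lemma 3.2.** *Every solution in $\mathcal K$ is global. For each $A>0$,*
$$
|t-s|\le AN(s)^{-3}\ \Longrightarrow\ N(t)\sim_AN(s),\quad|z(t)-z(s)|\lesssim_AN(s)^{-1}. \tag{3.2}
$$
*Some solution in $\mathcal K$ has $N(t)\ge1$ for all $t\in\mathbb R$.*

*Proof.* By compactness and (L1), a solution in $\mathcal K$ extends by $cN(t)^{-3}$ in both directions from any time $t$. This gives global existence if $p=3$.

If $p=5$ and the lifespan has a finite endpoint $T_*$, then $N(t)\to\infty$ as $t\to T_*$. By compactness $u(t)\rightharpoonup0$ in $\dot H^1$, so $u(t)\to0$ in $L^2_{\rm loc}$. Then (2.6) gives $\int\chi(|z|/R)u(0)^2\lesssim|T_*|/R$ for all $R$. Hence $u=0$, a contradiction.

By (L2), the flow is continuous on the compact set $[-A,A]\times\mathcal K_0$. This gives (3.2).

For the last assertion let $p=5$, take any solution in $\mathcal K$, and put $\lambda=N^{-3}$. We have $\lambda(t)=o(|t|)$ as $|t|\to\infty$. Otherwise $\lambda(t_n)\ge\epsilon|t_n|\to\infty$ along some sequence, and (3.2) would give $\lambda(0)\sim_\epsilon\lambda(t_n)$.

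So $\lambda(t)/(n+|t|)$ attains its maximum $m_n$ at some $t_n$, and $m_n\to0$. Translate and rescale the solution so that time $t_n$ becomes time $0$ and the datum lies in $\mathcal K_0$. The new solutions satisfy
$$
\lambda_n(s)=\frac{\lambda(t_n+\lambda(t_n)s)}{\lambda(t_n)}\le1+m_n|s| .
$$
A subsequential limit of their data yields a solution in $\mathcal K$ with $\lambda\le1$ everywhere. ∎

**From now on, fix such a solution $u$ with $N(t)\ge1$, and put $F=u^p$.** Constants may depend on $u$. By compactness and $N\ge1$,
$$
\lim_{R\to\infty}\sup_t\int_{|z-z(t)|>R}e(t)=0,\qquad\lim_{\nu\to0}\sup_t\|\nabla u_{\le\nu}(t)\|_2=0. \tag{3.3}
$$

**Lemma 3.3.** *For all $t$ and $\mu$,*
$$
u_\mu(t)=\int_{-\infty}^tU(t-s)\partial_xF_\mu(s)\,ds=-\int_t^\infty U(t-s)\partial_xF_\mu(s)\,ds. \tag{3.4}
$$
*The integrals converge weakly in $L^2$ and absolutely in $L^\infty$.*

*Proof.* Absolute convergence follows from Lemmas 2.1(a) and 2.4. It remains to show that $U(-s)u(s)\rightharpoonup0$ in $\mathcal H$ as $|s|\to\infty$. Approximate $\mathcal K_0$ to within $\epsilon$ by finitely many Schwartz functions. For $\hat\psi\in C_c^\infty(\mathbb R^3\setminus\{0\})$ this gives
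$$
|\langle u(s),U(s)\psi\rangle|\le C_\psi\epsilon+C_\epsilon N(s)^{-5/2}\|U(s)\psi\|_\infty .
$$
The last term tends to $0$ by Lemma 2.1(d). ∎

## 4. Finite mass and a fixed scale

**Proposition 4.1.** *The set $\{u(t,\cdot+z(t)):t\in\mathbb R\}$ is precompact in $H^1$. Moreover,*
$$
|z(t)-z(s)|\lesssim1+|t-s|,\qquad\sup_t\|u\|_{L^{12}([t,t+1]\times\mathbb R^3)}<\infty. \tag{4.1}
$$

*Proof.* If $N(t)$ is bounded, (4.1) follows from (3.2), compactness and Lemma 2.3. This settles $p=3$. Let $p=5$.

**Step 1. The solution drifts to the left.** We show that there are $c_0,C_0>0$ with
$$
x(t)-x(s)\le C_0-c_0(t-s)\qquad\text{for all }t\ge s. \tag{4.2}
$$
There are $R_0,c>0$ such that $\int_{|x|<R_0}f^4f_x^2\ge c$ for all $f\in\mathcal K_0$. Otherwise compactness and Fatou's lemma would give $f\in\mathcal K_0$ with $\partial_x(f^3)=0$, which is impossible since $0\neq f^3\in L^2$. By scaling and $N\ge1$,
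$$
\int_{|x-x(\tau)|<R_0}u^4u_x^2(\tau,z)\,dz\ge cN(\tau)^2 .
$$

Put $J=\int_s^tN(\tau)^2d\tau\ge t-s$. Cut $[s,t]$ at the times $\tau_0=s$, $\tau_{j+1}=\tau_j+N(\tau_j)^{-3}$. By (3.2), the displacement on each complete subinterval is $\lesssim N(\tau_j)^{-1}\sim\int_{\tau_j}^{\tau_{j+1}}N^2$. Hence
$$
|x(\tau)-x(s)|\lesssim1+J\qquad(s\le\tau\le t). \tag{4.3}
$$
So it suffices to prove (4.2) for large $J$.

Take $\varphi(x)=J\tanh((x-x(s))/J)$. By (4.3), $\varphi'\gtrsim1$ where $|x-x(\tau)|<R_0$. Also $|\varphi'''|\lesssim J^{-2}$. Then (2.7) gives
$$
\int\varphi\,e(t)-\int\varphi\,e(s)\le-c'J+CJ^{-1}.
$$
Since $|\varphi(x)-\varphi(x(\tau))|\le\min(|x-x(\tau)|,2J)$, (3.3) shows that the left side is $E\,\varphi(x(t))+o(J)$, uniformly in $s,t$. For large $J$ we get $\varphi(x(t))\le-c''J$. Hence $x(t)-x(s)\le-c''J\le-c''(t-s)$, which proves (4.2).

**Step 2. $F$ is bounded in $L^1$.** Put $\alpha_\mu=\mu^{-1}\sup_t\|u_\mu(t)\|_\infty$. Bernstein's inequality gives $\alpha_\mu\lesssim\mu^{-1/2}$. By (3.4) and Lemma 2.1(a), $\alpha_\nu\lesssim\sup_t\|F_\nu(t)\|_1$.

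Given $\epsilon>0$, use (3.3) to choose $\nu_0$ such that $v=u_{\le\nu_0}$ satisfies $\sup_t\|\nabla v\|_2\le\epsilon$. Then
$$\|u^5-v^5\|_1\lesssim\|u_{>\nu_0}\|_3\|\nabla u\|_2^4\le C_\epsilon.$$
Applying Lemma 2.4 to $v$, we get
$$
\alpha_\nu\le C_\epsilon+C\epsilon^4\Big(\sum_{\mu\le\nu}\frac\mu\nu\alpha_\mu+\sup_{\mu>\nu}\alpha_\mu\Big).
$$
For $\sigma>0$, the number $A_\sigma=\sup_\mu\alpha_\mu/(1+(\sigma/\mu)^{1/2})$ is finite. The last inequality gives $A_\sigma\le C_\epsilon+C'\epsilon^4A_\sigma$, with $C'$ independent of $\sigma$ and $\epsilon$. Fix $\epsilon$ small and let $\sigma\to0$. We obtain $\sup_\mu\alpha_\mu<\infty$.

By (1.2), $u^2\lesssim\mathcal Gu$. Hence $\int|u|^5\lesssim\|\mathcal Gu\|_2\|u\|_6^3\lesssim1$.

**Step 3. Decay in $x$.** We show that
$$
\omega(R):=\sup_t\int_{|x-x(t)|>R}|u(t)|^5\lesssim(1+R)^{-1}. \tag{4.4}
$$
Let $R\ge4C_0$ and $x>x(t)+R$, and use the integral over $s\ge t$ in (3.4). By (4.2), source points $(x',y')$ with $|x'-x(s)|\le R/2$ satisfy $|x-x'|\ge R/4$. The rest of $F(s)$ has $L^1$ norm at most $\omega(R/2)$. Lemma 2.1(a) and Step 2 give
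$$
|u_\mu(t,z)|\lesssim\int_0^\infty\frac{\mu^4\,d\tau}{(\mu^3\tau+\mu R)^{4/3}}+\mu\,\omega(R/2)\lesssim\mu^{2/3}R^{-1/3}+\mu\,\omega(R/2).
$$
For $x<x(t)-R$ the same bound follows from the integral over $s\le t$.

We also have $|u_\mu|\le\mu^{-1}\mathcal Gu$. So on $\{|x-x(t)|>R\}$, (1.2) gives
$$
|u|\lesssim R^{-1/5}(\mathcal Gu)^{2/5}+\big(\omega(R/2)\,\mathcal Gu\big)^{1/2}.
$$
Considering at each point which term is larger, we get
$$
|u|^5\lesssim R^{-1}(\mathcal Gu)^2+\omega(R/2)\,|u|^3\,\mathcal Gu .
$$
Integrate over $|x-x(t)|>R$. By (3.3), the $L^6$ norm of $u$ on this set is uniformly small for large $R$. Thus $\omega(R)\le C/R+\frac14\omega(R/2)$ for large $R$. Since $\omega$ is bounded, iteration proves (4.4).

**Step 4. Low frequencies.** Pair the two formulas in (3.4) at a time $t_0$, taking the two weak limits one after the other. This gives
$$
\|u_\nu(t_0)\|_2^2\le\int_{t_0}^\infty\!\int_{-\infty}^{t_0}\big|\langle F(t),\partial_x^2P_\nu^2U(t-s)F(s)\rangle\big|\,ds\,dt .
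$$
The kernel here is $\nu$ times a kernel of the type in Lemma 2.1. Let $\nu$ be so small that $C_1\nu^2\le c_0/4$, and put $\tau=t-s$.

If $\tau\ge4C_0/c_0$, then $|x(t)-x(s)|\ge\frac34c_0\tau$ by (4.2). Split each of $F(t)$ and $F(s)$ into the part within $x$-distance $c_0\tau/4$ of its own centre and the rest. The two near parts are separated by at least $c_0\tau/4$, so Lemma 2.1(b) applies to their pairing. For the other pairings use Lemma 2.1(a) and (4.4). The integrand is therefore
$$
\lesssim\nu^5\big[(1+\nu\tau)^{-10}+(1+\tau)^{-1}(1+\nu^3\tau)^{-4/3}\big].
$$
By Step 2, this also holds for $\tau\le4C_0/c_0$. Integrating against $\tau\,d\tau$ gives $\|u_\nu(t_0)\|_2^2\lesssim\nu^3+\nu^2$. Thus, for small $\nu$,
$$
\sup_t\|u_{\le\nu}(t)\|_2\lesssim\nu. \tag{4.5}
$$

**Step 5. Conclusion.** By (4.5), the conserved mass $M$ is finite, and it is positive since $u\ne0$. Suppose $N(t_n)\to\infty$. For fixed $\nu$ and $\mu$, compactness gives $\|\nabla u_{\le\mu}(t_n)\|_2\to0$, so $\limsup_n\|u_{>\nu}(t_n)\|_2\lesssim\mu^{-1}$. Letting $\mu\to\infty$ and using (4.5), we get $M\lesssim\nu^2$ for all small $\nu$. This is a contradiction.

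So $N(t)$ is bounded, and the centred orbit is precompact in $\dot H^1$. By (4.5) it is also precompact in $L^2$. ∎

## 5. A convex weight adapted to a planar set

**Lemma 5.1.** *Let $\Omega\subset\mathbb R^2$ be bounded, open and nonempty. There is a convex $\theta_0\in C^{1,1}(\mathbb R^2)$ such that*
$$
|\nabla\theta_0|\le(|\Omega|/\pi)^{1/2},\qquad0\le D^2\theta_0\le I\ \text{ a.e.},\qquad\Delta\theta_0\ge1\ \text{ a.e. in }\Omega .
$$

*Proof.* Let $L=(|\Omega|/\pi)^{1/2}$. By the theorems of Brenier and McCann [V, Theorems 2.12 and 4.8], there is a convex function $\psi$ whose gradient pushes Lebesgue measure on $\Omega$ to Lebesgue measure on the disc $B(0,L)$, and whose Alexandrov Hessian satisfies $\det D^2\psi=1$ a.e. in $\Omega$. In particular $\operatorname{tr}D^2\psi\ge2$ a.e. in $\Omega$.

Replace $\psi$ by the supremum of its affine minorants with slope in $B(0,L)$. This does not change it on $\Omega$, and makes it $L$-Lipschitz on $\mathbb R^2$.

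The Hessian of $\psi$ may be unbounded. We correct this by the Lasry–Lions regularization [LL]. Let $h=\frac12|y|^2-\psi$, let $\Gamma=h^{**}$ be its convex envelope, and put
$$\theta_0=\tfrac12|y|^2-\Gamma\ge\psi.$$
Writing out the two Legendre transforms gives
$$
\theta_0(y)=\inf_a\sup_b\big\{\psi(y+a+b)+\tfrac12|a|^2-\tfrac12|b|^2\big\}.
$$
So $\theta_0$ is $L$-Lipschitz. The supremum is jointly convex in $(y,a)$, so $\theta_0$ is convex. Since $\Gamma$ is convex too, $0\le D^2\theta_0\le I$ in distributions, and $\theta_0\in C^{1,1}$.

At almost every $y\in\Omega$, both $\psi$ and $\theta_0$ have second-order expansions and $\operatorname{tr}D^2\psi(y)\ge2$. Fix such a point.

If $\theta_0(y)=\psi(y)$, then $\theta_0-\psi$ has a minimum at $y$. Hence $\Delta\theta_0(y)\ge2$.

Otherwise $\Gamma(y)<h(y)$. Since $h$ is continuous and superlinear, the infimum in Carathéodory's formula for the convex envelope is attained. That is, there is a convex combination $y=\sum\lambda_iy_i$ with all $\lambda_i>0$ and $\Gamma(y)=\sum\lambda_ih(y_i)$. The points $y_i$ are not all equal to $y$. Since $\Gamma\le h$ is convex, it is affine on their convex hull. This hull contains a segment with midpoint $y$, in some unit direction $\mathbf e$. Then $\partial_{\mathbf e}^2\theta_0(y)=1$, and convexity gives $\Delta\theta_0(y)\ge1$. ∎

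## 6. The Morawetz argument

Let $\theta=\theta(y)$ be smooth, with bounded derivatives of every positive order, $0\le D^2\theta\le I$ and $|\nabla\theta|\le L$, where $L\ge1$. For $\delta>0$ define
$$
A=\nabla\theta\cdot\nabla_y+\tfrac12\Delta\theta,\qquad B=\partial_x^{-1}(1-Q_\delta),\qquad V(t)=\tfrac12\langle Au(t),Bu(t)\rangle .
$$
The operators $A$ and $B$ are antisymmetric, and $A$ commutes with every Fourier multiplier in $x$. Put
$$
\varepsilon(\delta)=\sup_t\big(\|Q_\delta u(t)\|_{H^1}+\delta\|Bu(t)\|_2\big).
$$
The symbols of $Q_\delta$ and $\delta B$ are bounded by $1$ and tend to $0$ a.e. as $\delta\to0$. By the precompactness in Proposition 4.1, $\varepsilon(\delta)\to0$. Clearly
$$
|V(t)|\lesssim L\,\varepsilon(\delta)/\delta. \tag{6.1}
$$
Here and below, implicit constants do not depend on $\theta$, $L$, $\delta$ or $T$.

For functions of time, write $\|h\|_*=\sup_\tau\|h\|_{L^2([\tau,\tau+1])}$. We have
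$$
F\in L^\infty_tL^1_z\cap L^1_{t,\rm loc}L^2_z,\qquad\big\|\,\|\nabla F\|_1\big\|_*<\infty. \tag{6.2}
$$
For $p=3$ this follows from the $H^1$ bound. For $p=5$ use also (4.1) and
$$\|F\|_2\le\|u\|_6\|u\|_{12}^4,\qquad\|\nabla F\|_1\le5\|\nabla u\|_2\|u\|_6^2\|u\|_{12}^2.$$

**Lemma 6.1.** *$V$ is locally absolutely continuous and, with $\gamma=\frac12-\frac1{p+1}>0$,*
$$
V'\ge\gamma\int\Delta\theta\,u^{p+1}-\tfrac14\|\Delta^2\theta\|_\infty M-\langle F,AQ_\delta u\rangle .
$$

*Proof.* Suppose first that $u_t=\partial_x(-\Delta u+F)$ with $u$ and $F$ smooth and $F$ arbitrary. Then
$$V'=\langle Bu_t,Au\rangle=\langle(1-Q_\delta)(-\Delta u+F),Au\rangle.$$
Put $\tilde u=(1-Q_\delta)^{1/2}u$. The linear term is $\langle-\Delta\tilde u,A\tilde u\rangle$, and the part coming from $\partial_x^2$ is $\langle\tilde u_x,A\tilde u_x\rangle=0$. Integrating by parts in $y$, we get
$$
V'=\int D^2\theta(\nabla_y\tilde u,\nabla_y\tilde u)-\tfrac14\int\Delta^2\theta\,\tilde u^2+\langle F,Au\rangle-\langle F,AQ_\delta u\rangle .
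$$
Apply this to $(u_{\le\mu},F_{\le\mu})$, integrate in time and let $\mu\to\infty$. Since $u\in C_tH^1$ and $F\in L^1_{t,\rm loc}L^2_z$, the identity holds for our solution.

The first term on the right is nonnegative, and $\|\tilde u\|_2^2\le M$. Finally, $\langle u^p,Au\rangle=\gamma\int\Delta\theta\,u^{p+1}$. ∎

The next estimate gains a full power of $\delta$, where Bernstein's inequality would give only $\delta^{1/2}$. The gain comes from the absence of a free wave in (3.4).

**Lemma 6.2.** *For $T\ge1$,*
$$\int_0^T|\langle F,AQ_\delta u\rangle|\,dt\lesssim T\big(L\delta+\varepsilon(\delta)\big).$$

*Proof.* By (3.4) and Lemma 2.1(c),
$$
\|Q_\delta u_\mu(t)\|_\infty\le\int k_\mu(t-s)\|F_\mu(s)\|_1\,ds,\qquad\|k_\mu\|_{L^1(\mathbb R)}\lesssim\delta .
$$
Also $\|F_\mu\|_1\lesssim\min(\|F\|_1,\mu^{-1}\|\nabla F\|_1)$. Put $v=Q_\delta u_{\le1}$ and $w=Q_\delta u_{>1}$. By (6.2) and the inequalities of Bernstein and Minkowski,
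$$
\sup_t\|\nabla v\|_\infty\lesssim\delta\sum_{\mu\le1}\mu\lesssim\delta,\qquad\big\|\,\|w\|_\infty\big\|_*\lesssim\delta\sum_{\mu>1}\mu^{-1}\lesssim\delta .
$$
Integrating by parts in the term containing $\nabla_yw$, we have
$$
\langle F,AQ_\delta u\rangle=\int F\,\nabla\theta\cdot\nabla_yv-\int w\,\nabla\theta\cdot\nabla_yF+\tfrac12\int\Delta\theta\,F\,(v-w).
$$
By (6.2) and Cauchy–Schwarz on unit time intervals, the first two terms contribute $O(TL\delta)$. At each time, the last term is $\lesssim\|u\|_{p+1}^p\|Q_\delta u\|_{H^1}\lesssim\varepsilon(\delta)$. ∎

### Proof of Theorem 1.1

The centred orbit of $u$ is precompact in $H^1$, and by conservation of energy its closure does not contain $0$. So there is $c_1>0$ such that, for all large $\rho$ and all $t$,
$$
\gamma\int_{|y-y(t)|\le\rho}u(t)^{p+1}\,dz\ge2c_1 .
$$
For $T\ge1$ let
$$\Omega=\bigcup_{0\le t\le T}B(y(t),2\rho)\subset\mathbb R^2.$$
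By (4.1), $\Omega$ is covered by the discs $B(y(j),2\rho+C)$ with $j=0,\dots,\lfloor T\rfloor$. Hence $|\Omega|\le C_\rho T$.

Take $\theta_0$ from Lemma 5.1. Let $\theta$ be its convolution with a standard nonnegative mollifier supported in $B(0,\rho)$. Then
$$
0\le D^2\theta\le I,\qquad|\nabla\theta|\le C_\rho\sqrt T,\qquad|\Delta^2\theta|\le C\rho^{-2},
$$
where $C$ is absolute. Moreover, $\Delta\theta(y)\ge1$ whenever $|y-y(t)|\le\rho$ for some $t\in[0,T]$.

Fix $\rho$, independently of $T$, so large that also $\frac14C\rho^{-2}M\le c_1$. Lemma 6.1 then gives $V'\ge c_1-\langle F,AQ_\delta u\rangle$ on $[0,T]$. Integrate, and use (6.1) and Lemma 6.2 with $L\sim\sqrt T$:
$$
c_1T\le C_2\Big(\sqrt T\,\frac{\varepsilon(\delta)}\delta+T^{3/2}\delta+T\varepsilon(\delta)\Big).
$$
The constant $C_2$ is independent of $T$ and $\delta$. Choose $\delta=\kappa T^{-1/2}$ with $\kappa=c_1/(2C_2)$, and divide by $T$:
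$$
\frac{c_1}2\le C_2(1+\kappa^{-1})\,\varepsilon(\kappa T^{-1/2}).
$$
The right side tends to $0$ as $T\to\infty$. This contradiction proves that $\mathcal E_c=\infty$.

Thus $\Lambda(a)<\infty$ for every $a$. Assertion 1 and scattering follow from (L1) and Lemma 2.3. The maps $u_0\mapsto u_\pm$ are bijective by (L1) with $t_0=\pm\infty$ and global existence. Cutting $\mathbb R$ into finitely many intervals on which (L1) applies shows that $u_0\mapsto u$ is smooth into $C_b(\mathbb R;\mathcal H)$. If $u_0\in H^k$, then $a\mapsto u_0(\cdot+a)$ is a $C^{k-1}$ map from $\mathbb R^3$ to $\mathcal H$. Hence $\partial^\alpha u\in C_b(\mathbb R;\mathcal H)$ for $|\alpha|\le k-1$. Together with conservation of mass, this proves assertion 3. ∎

## References

- [ACP] G. Alberti, M. Csörnyei, D. Preiss, *Structure of null sets in the plane and applications*, European Congress of Mathematics, EMS, 2005.
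- [ChK] M. Christ, A. Kiselev, *Maximal functions associated to filtrations*, J. Funct. Anal. 179 (2001).
- [CKSTT] J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, *Global well-posedness and scattering for the energy-critical nonlinear Schrödinger equation in $\mathbb R^3$*, Ann. of Math. 167 (2008).
- [CLS] L. Campos, F. Linares, T. S. R. Santos, *Large data scattering for the defocusing $k$-dispersion generalized Benjamin–Ono equation in the energy space*, arXiv:2606.06463.
- [CoK] S. Correia, S. Kinoshita, *Global well-posedness and scattering for the 2D modified Zakharov–Kuznetsov equation*, arXiv:2507.23397.
- [D] B. Dodson, *Global well-posedness and scattering for the defocusing, mass-critical generalized KdV equation*, Ann. PDE 3 (2017).
- [FLP] L. G. Farah, F. Linares, A. Pastor, *A note on the 2D generalized Zakharov–Kuznetsov equation: local, global, and scattering results*, arXiv:1108.3714.
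- [FLPV] L. G. Farah, F. Linares, A. Pastor, N. Visciglia, *Large data scattering for the defocusing supercritical generalized KdV equation*, arXiv:1707.03455.
- [G1] A. Grünrock, *A remark on the modified Zakharov–Kuznetsov equation in three space dimensions*, Math. Res. Lett. 21 (2014).
- [G2] A. Grünrock, *On the generalized Zakharov–Kuznetsov equation at critical regularity*, arXiv:1509.09146.
- [HK] S. Herr, S. Kinoshita, *The Zakharov–Kuznetsov equation in high dimensions: small initial data of critical regularity*, arXiv:2008.10256.
- [Ki] S. Kinoshita, *Well-posedness for the Cauchy problem of the modified Zakharov–Kuznetsov equation*, Funkcial. Ekvac. 65 (2022).
- [KM] C. Kenig, F. Merle, *Global well-posedness, scattering and blow-up for the energy-critical, focusing, non-linear Schrödinger equation in the radial case*, Invent. Math. 166 (2006).
- [KV] R. Killip, M. Visan, *The focusing energy-critical nonlinear Schrödinger equation in dimensions five and higher*, Amer. J. Math. 132 (2010).
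- [LL] J.-M. Lasry, P.-L. Lions, *A remark on regularization in Hilbert spaces*, Israel J. Math. 55 (1986).
- [LR] F. Linares, J. P. G. Ramos, *Maximal function estimates and local well-posedness for the generalized Zakharov–Kuznetsov equation*, arXiv preprint, May 2020.
- [LS] F. Linares, J.-C. Saut, *The Cauchy problem for the 3D Zakharov–Kuznetsov equation*, Discrete Contin. Dyn. Syst. 24 (2009).
- [Seg] J. Segata, *Scattering problem for Zakharov–Kuznetsov equation in three space dimensions*, arXiv:2603.01338.
- [Ser] D. Serre, *Divergence-free positive symmetric tensors and fluid dynamics*, Ann. Inst. H. Poincaré Anal. Non Linéaire 35 (2018).
- [T] T. Tao, *Two remarks on the generalised Korteweg–de Vries equation*, Discrete Contin. Dyn. Syst. 18 (2007).
- [V] C. Villani, *Topics in Optimal Transportation*, Graduate Studies in Mathematics 58, AMS, 2003.
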